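# Infinite Hamiltonian packings by rational Lagrangian submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many pairwise disjoint Hamiltonian images a rational Lagrangian submanifold can have. We prove that every symplectic manifold of dimension at least 36 contains a closed Lagrangian submanifold which is monotone in a Darboux ball and has infinitely many such images. When the symplectic form is integral, this Lagrangian can be chosen Bohr–Sommerfeld at any sufficiently large level.

## §1 Introduction and main results

Let $(M,\omega)$ be a symplectic manifold of dimension $2n$, and let $L\subset M$ be a closed Lagrangian submanifold. One calls $L$ *rational* if $\omega(\pi_2(M,L))=\sigma(L)\mathbb Z$ for some $\sigma(L)>0$. For closed $M$, Chekanov [Ch2] showed that a Hamiltonian diffeomorphism $\varphi$ of Hofer norm less than $\sigma(L)$ cannot displace such an $L$. Liu [Li] proved that $L\cap\varphi(L)$ then contains at least as many points as the cup-length of $L$, without any transversality assumption.

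Thus disjoint Hamiltonian images of a rational Lagrangian stay a definite distance apart. One may ask whether a closed manifold has room for only finitely many of them. The *packing number* of $L$ is the largest number of pairwise disjoint images of $L$ under compactly supported Hamiltonian diffeomorphisms of $M$ (see [BK], [BCC]). On closed surfaces it is finite. Polterovich and Shelukhin [PS] proved finiteness for certain displaceable tori in $S^2\times S^2$, and deduced that these tori satisfy the Lagrangian Poincaré recurrence conjecture of Ginzburg and Viterbo.

Infinite packings are known for *irrational* tori. In dimension at least six they follow from the work of Chekanov [Ch1] and Chekanov–Schlenk [CS], and in dimension four they were found by Brendel and Kim [BK]. Broćić and Shelukhin [BS] used irrational tori to disprove the recurrence conjecture. In these examples the disjoint images are nearby fibres of a torus fibration. This cannot happen for a rational Lagrangian in a Darboux ball, since a $C^1$-close Hamiltonian image is then an exact graph and must meet it.

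Accordingly, [BS] singles out the Bohr–Sommerfeld Lagrangians as the class in which recurrence may survive. Hind and Kerman [HK] asked how many disjoint Bohr–Sommerfeld tori a compact symplectic manifold can contain. Upper bounds in the monotone case are given in [HK] and [F].

We show that in high dimension rationality does not bound the packing number.

**Theorem.** *Let $(M,\omega)$ be any symplectic manifold of dimension $2n\ge 36$. For every sufficiently small $\sigma>0$ there are a Darboux ball $B\subset M$ and a Lagrangian $L\subset B$, diffeomorphic to $T^7\times S^{n-7}$, with the following properties.*

1. *$L$ is monotone in $B$, and $\omega(\pi_2(B,L))=\sigma\mathbb Z$.*
2. *There are Hamiltonian diffeomorphisms $\varphi_0,\varphi_1,\dots$, compactly supported in $B$, such that the submanifolds $\varphi_i(L)$ are pairwise disjoint.*

We have $\omega(\pi_2(M,L))=\omega(\pi_2(M))+\sigma\mathbb Z$. Moreover, the holonomy of a prequantum line bundle along a loop in $L$ is determined by the area that the loop bounds in $B$. Taking $\sigma=1/N$ therefore gives the following.

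**Corollary 1.** *Let $[\omega]$ be integral and $2n\ge36$. For every sufficiently large $N$, $M$ contains a Lagrangian of infinite packing number which is Bohr–Sommerfeld of level $N$ and has $\sigma(L)=1/N$. This applies in particular to $\mathbb CP^n$.*

The recurrence theorem of [PS] bounds the density of return times from below, uniformly in the diffeomorphism. There is no such bound for Bohr–Sommerfeld Lagrangians in general.

**Corollary 2.** *Let $2n\ge72$ and let $\sigma>0$ be small. There is a closed Lagrangian $L$ in a Darboux ball $B\subset M$, satisfying (1), with the following property. For every $N\ge1$ there is a Hamiltonian diffeomorphism $\varphi$, compactly supported in $B$, such that $\varphi^j(L)\cap L\neq\varnothing$ exactly when $N$ divides $j$.*

In §2 we associate Lagrangians to periodic functions. This is a variant of the circle bundle constructions of Audin–Lalonde–Polterovich [ALP] and Mohnke [Mo]. Separating sheets by moving them in an extra factor is an idea from symplectic folding, as in Guth [G]. In §3 we use Ledrappier's subshift [Le] to construct uniformly bounded functions whose differences have no small critical values. In §4 we use the self-similarity of this subshift to connect all the resulting Lagrangians by Hamiltonian isotopies inside one ball.

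## §2 Lagrangian submanifolds defined by periodic functions

Fix $m\ge11$ and $l\ge5$, and put $n=m+2+l$. Let
$$\mathcal S=\{(p,k)\in\mathbb Z^2\mid p\equiv k \bmod 2\},\qquad G=\{(p,k)\in\mathcal S\mid 3\text{ divides }p\}.$$
These lattices act on $\mathbb R^2$ by $(x,t)\mapsto(x+p,\,t+8k)$. Put
$$Q=(\mathbb R^2/G)\times S^m,\qquad Q'=(\mathbb R^2/2G)\times S^m.$$
We write points of $S^m\subset\mathbb R^{m+1}$ as $s=(s',s'',\dots)$ with $s',s''\in\mathbb R^6$.

For a manifold $P$, give $T^*P\times\mathbb C^l$ the coordinates $(q,y,X+iY)$ and the Liouville form $\lambda_0=y\,dq-Y\cdot dX$. A smooth map $\mathbf f=(f,C):P\to\mathbb R\times\mathbb R^{l-1}$ defines a diffeomorphism
$$\Psi_{\mathbf f}(q,y,X,Y)=(q,\ y+df+Y\cdot d\mathbf f,\ X+\mathbf f(q),\ Y).\tag{2.1}$$
It satisfies $\Psi_{\mathbf f}^*\lambda_0=\lambda_0+df$ and $\Psi_{\mathbf f+\mathbf g}=\Psi_{\mathbf f}\Psi_{\mathbf g}$.

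Let $K\subset\mathbb C^l$ be a closed Lagrangian. Suppose that $\mathbf f$ is defined on $P=(\mathbb R^2/H)\times S^m$, where $H\subset G$ has finite index. Applying $\Psi_{\mathbf f}$ to $P\times K$ and projecting to $T^*Q\times\mathbb C^l$ gives an immersed Lagrangian $L_G(\mathbf f)$. If $H\subset2G$, we define $L_{2G}(\mathbf f)\subset T^*Q'\times\mathbb C^l$ in the same way.

Two maps $\mathbf f,\mathbf f'$ on $\mathbb R^2\times S^m$, with difference $(F,\Delta)$, are called *$\delta$-separated* if at every point
$$|F|\ge\delta,\quad\text{or}\quad|\Delta|\ge\delta,\quad\text{or}\quad|dF|>\delta|d\Delta|.\tag{2.2}$$
If $\Delta\equiv0$, this holds whenever $F$ has no critical value in $[-\delta,\delta]$. It also holds, for small $\delta$, wherever $|F|+|dF|$ is bounded below and $|d\Delta|$ is bounded above.

**Lemma 2.1.** *Let $\delta\le1$, and let $K$ lie in the ball of radius $\delta/3$ about $0$.*

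*(a) If $\mathbf f$ is $\delta$-separated from its translates by $G\setminus H$, then $L_G(\mathbf f)$ is embedded. A path of such maps gives a Hamiltonian isotopy, supported arbitrarily near its track.*

*(b) If $\mathbf f$ is $\delta$-separated from all $G$-translates of $\mathbf f'$, then $L_G(\mathbf f)\cap L_G(\mathbf f')=\varnothing$.*

*The same statements hold for $2G$.*

*Proof.* Suppose that two sheets meet. By (2.1), the corresponding difference satisfies $|F|,|\Delta|\le2\delta/3$ and
$$(1+Y_1)\,dF+(Y_2,\dots,Y_l)\cdot d\Delta=0.$$
Hence $|dF|\le\frac\delta2|d\Delta|$, which contradicts (2.2). The Liouville class of $L_G(\mathbf f)$ is the pull-back of that of $K$. So a path of embeddings of this form is an exact Lagrangian isotopy, and it extends to a Hamiltonian isotopy. $\blacksquare$

Let $P$ be a closed manifold of dimension $n-l$. By a *tube* we mean the product of a closed disc bundle in $T^*P$ with closed balls about $0$ in factors of $\mathbb C^l$. A tube is preserved by the maps
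$$s_c(q,y,Z)=(q,c^2y,cZ),\qquad 0<c\le1.$$
An exact symplectic embedding of a tube into $\mathbb C^n$ restricts on $P$ to an exact isotropic embedding, with a framing of its symplectic normal bundle. We call this its *core*.

**Lemma 2.2.** *Every framed exact isotropic immersion $P\to\mathbb C^n$ is regularly homotopic to the core of an exact embedding of any given tube. Two exact embeddings of a tube with regularly homotopic cores differ by a compactly supported Hamiltonian diffeomorphism of $\mathbb C^n$.*

Here regular homotopies are taken through framed exact isotropic immersions.

*Proof.* An exact isotropic immersion can be perturbed by applying small Hamiltonian flows to one local branch at a time. These perturbations move any point in any direction. Since $2\dim P+1<2n$, transversality removes the double points of an immersion. It also removes those of a one-parameter family, relative to embedded endpoints. The framings follow by continuity.

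Weinstein's isotropic neighbourhood theorem [W], with its proof by Moser's method, holds with parameters and relative to endpoints. It gives an embedding $\Phi$, respectively a path of embeddings, of a small neighbourhood of $P$. These are exact because their cores are exact.

For small $c$ the map $\Phi^c=c^{-1}\Phi\circ s_c$ is an exact embedding of the whole tube. If $\Phi$ was already defined on the whole tube, it is joined to $\Phi^c$ by varying $c$. Finally, a path of exact embeddings of a compact domain extends to a compactly supported Hamiltonian isotopy. $\blacksquare$

Let $\vartheta_1,\vartheta_2$ be the linear coordinates on $\mathbb R^2$ dual to a basis of $G$. Let $\gamma:\mathbb R/\mathbb Z\to\mathbb C$ be a figure eight enclosing signed area zero, and let $W:S^m\to\mathbb C^m$ be Whitney's Lagrangian immersion. Then
$$j=(\gamma(\vartheta_1),\gamma(\vartheta_2),W,0):Q\to\mathbb C^{n-l}\times\mathbb C^l$$
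is an exact isotropic immersion with a constant framing. Given a tube $\mathcal U\subset T^*Q\times\mathbb C^l$, we fix an exact embedding $\Phi:\mathcal U\to\mathbb C^n$ whose core is regularly homotopic to $j$. The Liouville and Maslov classes of $\Phi(Q\times K)$ are pulled back from $K$, because $\gamma$ has rotation number zero.

There are two natural maps $Q'\to Q$: the fourfold covering $\pi$, and the diffeomorphism $\Theta_0(x,t,s)=(x/2,t/2,s)$. We use the same letters for their cotangent lifts times the identity of $\mathbb C^l$. Put
$$\iota=(\cos\pi\vartheta_1,\sin\pi\vartheta_1,\cos\pi\vartheta_2,\sin\pi\vartheta_2).$$
For $v\in G$, the function $|\iota(\cdot+v)-\iota|^2$ is constant. It equals $0$ if $v\in2G$, and $4$ or $8$ otherwise. Padding $\iota$ with zeros, we define, for a constant $\kappa>0$,
$$\mathbf g=(\kappa\langle\iota,s''\rangle,\ \iota),\qquad\Xi=\pi\circ\Psi_{\mathbf g}.\tag{2.3}$$

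**Lemma 2.3.** *Let $\mathcal U'\subset T^*Q'\times\mathbb C^l$ be a tube on which $|(Z_2,\dots,Z_l)|\le\frac12$, and let $\mathcal U$ be sufficiently large. Then there is a compactly supported Hamiltonian diffeomorphism $\psi$ of $\mathbb C^n$ with $\psi\circ\Phi\circ\Xi=\Phi\circ\Theta_0$ on $\mathcal U'$.*

*Proof.* The values of $\iota$ at distinct points of a fibre of $\pi$ are at distance at least $2$. Hence $\Xi$ is injective on $\mathcal U'$.

Scaling $\mathbf g$ to zero shows that the core of $\Phi\Xi$ is regularly homotopic to $j\pi$. The core of $\Phi\Theta_0$ is regularly homotopic to $j\Theta_0$. These two immersions differ only in that $j\pi$ traverses each figure eight twice.

Closed immersed plane curves with zero signed area and equal rotation number are regularly homotopic through such curves. This is the $h$-principle for Legendrian immersions of the circle in $\mathbb R^3$ [EM]. Now apply Lemma 2.2. $\blacksquare$

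## §3 Periodic functions without small critical values

We call the elements $(p,k)\in\mathcal S$ *sites*, and we call $k$ the *row*. A *pattern* is a map $\xi:\mathcal S\to\{\pm1\}$ satisfying Ledrappier's rule
$$\xi(p,k+1)=\xi(p-1,k)\,\xi(p+1,k).\tag{3.1}$$
When two patterns are compared, we say that a site *agrees* or *differs*. By (3.1), a site differs exactly when one of its two parents differs and the other agrees.

We shall attach a function to each pattern. Informally, each site displays its sign by a bump function for a while, and then leaves a trace which decays exponentially in $t$. The agreeing sites of two patterns form triangles which close up as $t$ grows. The difference of the two functions would have a small critical value at the top of each triangle. An additional term pushes this value through zero before the triangle closes.

Let $\chi$ be a smooth function with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$, and $\chi'>0$ on $(0,1)$. Put $\chi_j(t)=\chi(t-j+1)$, so that $\chi_j$ rises on $[j-1,j]$. Choose smooth even functions $R,\alpha,\beta:\mathbb R\to[0,1]$ as follows.

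- $R=1$ on $[0,0.1]$, $R'<0$ on $(0.1,0.2)$, and $R=0$ on $[0.2,\infty)$.
- $\alpha=1$ on $[0,0.85]$, $\alpha'<0$ on $(0.85,1.15)$, and $\alpha=0$ on $[1.15,\infty)$. Moreover $\alpha(x+1)^2+\alpha(x-1)^2=1$ on $[-1,1]$.
- $\beta=1$ on $[0,1.2]$ and $\beta=0$ on $[1.3,\infty)$.

Let $\zeta$ be smooth and supported in $[-0.15,0.15]$, with $|\zeta|\le0.15$ and $\zeta(x)=x$ on $[-0.1,0.1]$. Put
$$\ell(t)=1+3.75\,\chi_6(t),\qquad A(x)=R(x/4.75),\qquad c_*=\min\{A(0.9),R(0.15),2^{-1/2}\}.$$
Thus $A$ is supported in $[-0.95,0.95]$, and $c_*>0$. Choose $\mu\in(0,c_*)$ to be a regular value of $A(x-1)/x$ on $[0.05,0.1]$.

The constants $\nu\ge1$ and $\varepsilon>0$ will be fixed after Lemma 3.3. For $0<\eta\le1$ define
$$\begin{aligned}
z_0(x,t)&=\mu\,(\chi_3(t)-\chi_5(t))\,\zeta(x-1),\\
\phi_\eta(x,t)&=(1-\chi_8(t))\Big[\chi_2(t+8)\,R\big(x/\ell(t+8)\big)+(\eta\chi_1(t)+\chi_4(t))\,\alpha(x)\Big],\\
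b(x,t)&=\varepsilon\,\chi_7(t)\,e^{-\nu(t-6)}\beta(x).
\end{aligned}$$
We call these the *tilt*, the *bump* and the *trace*. Let $i(p)\in\{1,2,3\}$ be the residue of $p$ modulo $3$, and set
$$f_\xi^\eta(x,t,s)=\frac12\sum_{(p,k)\in\mathcal S}\xi(p,k)\big[z_0+\phi_\eta\,s'_{i(p)}+b\,s'_{3+i(p)}\big](x-p,\,t-8k).\tag{3.2}$$
These functions are smooth and are $C^1$-bounded uniformly in $\xi$ and $\eta$. The assignment $\xi\mapsto f^\eta_\xi$ commutes with translations by $G$.

Write
$$F=f_\xi^\eta-f_{\xi'}^{\eta'}=z(x,t)+\langle w(x,t),s\rangle,\qquad E=|w|^2=\mathcal B+|u|^2.$$
Here $\mathcal B$ comes from the bumps, and $u\in\mathbb R^3$ comes from the traces. Where $E>0$, the critical points and critical values of $F$ are those of the two functions $z\pm\sqrt E$.

We call $(z,E)$ *$\delta$-regular* at a point if $E>0$ there, and neither of $z\pm\sqrt E$ has a critical point there with value in $[-\delta,\delta]$. We use two sufficient conditions:

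- $E\ge c^2$ and $|z|\le\frac12\sqrt E$, where $c>2\delta$;
- $E>0$, $dz=0$ and $dE\ne0$.

A *cell* is a rectangle $[q-1,q+1]\times[8k,8k+8]$ with $(q,k+1)\in\mathcal S$. In a cell we measure $(x,t)$ from $(q,8k)$. Let $c_\pm$ and $c_0$ be the values of $\frac12(\xi-\xi')$ at $(q\pm1,k)$ and $(q,k+1)$. Let $d_\pm$ be the values of $\frac12(\eta\xi-\eta'\xi')$ at $(q\pm1,k)$. Put $A_\pm=A(x\mp1)$ and $\alpha_\pm=\alpha(x\mp1)$.

Only these three sites have nonzero bumps in the cell, and their directions are orthogonal. Hence
$$\begin{aligned}
\mathcal B&=(1-\chi_8)^2\sum_\pm\big(c_\pm(A_\pm+\chi_4\alpha_\pm)+d_\pm\chi_1\alpha_\pm\big)^2+c_0^2\,\chi_2^2\,R(x/\ell)^2,\\
z&=c_-\,\mu\,(\chi_3-\chi_5)\,\zeta(x).
\end{aligned}\tag{3.3}$$
If $c_\pm\ne0$, then $d_\pm=c_\pm\bar\eta$, where $\bar\eta=\frac12(\eta+\eta')$. Otherwise $|d_\pm|=d$, where $d=\frac12|\eta-\eta'|$. Note also that $|z|\le c_*/2$.

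**Lemma 3.1.** *Suppose that $\xi$ and $\xi'$ agree on at most $N$ consecutive sites of any row. Let $8k\le t\le8k+8$, and let $u^-$ be the contribution to $u$ of the rows below $k$. Put $\varepsilon_N=\frac12\varepsilon e^{-\nu(8N+10)}$. Then $\partial_tu^-=-\nu u^-$ and $|u^-|\le2\varepsilon$. Moreover:*

*(a) If $(p,k)$ agrees and $|x-p|\le1$, then $|u^-|\ge\varepsilon_N$ and $|\partial_xu^-|\le C_0|u^-|$, where $C_0$ depends only on $\beta$.*

*(b) If $(q,k+1)\in\mathcal S$ and $|x-q|\le0.2$, then $|u^-|\ge\varepsilon_N$ and $\partial_xu^-=0$.*

*Proof.* Row $k-j$ has amplitude $a_j=\varepsilon e^{-\nu(t-8k+8j-6)}$. At most two of its sites contribute at $x$, and they do so in orthogonal directions. So the contribution of this row has norm at most $\sqrt2\,a_j$. The norm is at least $a_j$ if a site of the row within distance $1$ of $x$ differs. All older rows together contribute less than $a_j/2$. The first assertions follow.

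(a) Let $j\ge1$ be minimal such that one of the sites $p-j,\,p-j+2,\dots,p+j$ of row $k-j$ differs. Row $k-j+1$ then has $j$ consecutive agreeing sites, so $j$ exists and $j\le N$. By (3.1), *all* the listed sites of row $k-j$ differ, and one of them is within distance $1$ of $x$.

For $1\le i<j$, every differing site of row $k-i$ is at distance at least $2$ from $x$, and so contributes nothing. Hence $|u^-|\ge a_j/2$, while $|\partial_xu^-|$ is at most a constant times $a_j$.

(b) For $|x-q|\le0.2$, each function $\beta(x-p)$ is constant. If $(q,k-1)$ differs, then $|u^-|\ge a_1/2$. Otherwise row $k-1$ contributes nothing, and the argument of (a) applies to the site $(q,k-1)$. It gives $|u^-|\ge a_j/2$ for some $j\le N+1$. $\blacksquare$

**Lemma 3.2.** *Suppose that $(p,k)$ differs, and put $x'=x-p$ and $t'=t-8k$. Then $\mathcal B\ge c_*^2$ on each of the sets*
$$\{|x'|\le0.15,\ -6\le t'\le7\},\qquad\{|x'|\le0.9,\ -2\le t'\le7\},\qquad\{|x'|\le1,\ 4\le t'\le7\}.$$
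*Moreover, $E\ge\kappa_0^2$ on $\{|x'|\le1,\ 7\le t'\le16\}$, where $\kappa_0=\min\{c_*,\frac12\varepsilon e^{-10\nu}\}$.*

*Proof.* The first assertion is read off from $\phi_\eta$.

For the second, only rows up to $k+1$ can contribute to $u$. If row $k+1$ contributes nothing, then $|u|$ is at least half the amplitude of row $k$, as in Lemma 3.1. Otherwise $t'>14$, and some differing site of row $k+1$ is at distance less than $1.3$ from $x$.

Suppose first that such a site is within distance $1$ of $x$. For $t'\le15$ the first assertion applies to it. For $t'\ge15$, $|u|$ is at least half the amplitude of row $k+1$.

If no such site is within distance $1$, then $x$ lies between a differing and an agreeing site of row $k+1$. Their child differs and is within distance $0.3$ of $x$. The first assertion applies to this child. $\blacksquare$

The next lemma treats the middle of a cell, where the bumps of the two parents meet.

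**Lemma 3.3.** *There are $\delta_0,\varepsilon_0,C_1>0$, independent of $\nu$ and $\varepsilon$, with the following property. Let $\mathcal B$ and $z$ be given by (3.3), with $0<\eta,\eta'\le\varepsilon_0$. Let $U(t)>0$ be a smooth function such that*
$$U+|U'|\le\varepsilon_0,\qquad U'<-C_1\max(\eta,\eta').$$
*Then $(z,E)$, with $E=\mathcal B+U$, is $\delta_0$-regular for $|x|\le0.2$ and $0\le t\le5$.*

*Moreover, for every $c>0$, the quantities $|h|+|dh|$, where $h=z\pm\sqrt E$, have a positive lower bound on $\{E\ge c^2\}$. This bound is independent of $\eta,\eta'$ and $U$.*

*Proof.* For $0\le t\le1$ we have $z=0$ and $\partial_t\mathcal B\le C_1\max(\eta,\eta')$, for a suitable $C_1$. So $\partial_tE<0$. From now on let $1\le t\le5$.

*Case 1: $c_-=c_+=0$.* Then $z=0$ and $E=d^2+U$, so $\partial_tE<0$.

*Case 2: exactly one parent differs.* After a reflection, let $c_-\ne0$ and $c_+=0$. In this case we use only the support of $z$ and the bound $|z|\le c_*/2$, so the reflection is harmless.

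By Lemma 3.2, $\mathcal B\ge c_*^2$ if $x\le-0.1$, and also if $t\ge2$ and $|x|\le0.15$. At all remaining points $z$ and $dz$ vanish.

If $t\le2$ and $-0.1<x<0.15$, the identity $\bar\eta^2-d^2=\eta\eta'$ gives
$$E=A_-^2+2\bar\eta A_-\alpha_-+\eta\eta'\alpha_-^2+d^2+\chi_2^2R^2+U.$$
Every term is nonincreasing in $x$, and the third has negative derivative. Hence $\partial_xE<0$.

If $x\ge0.15$, then $E=d^2+\chi_2^2R^2+U$. Where $\chi_2R\ne0$ we get $\partial_xE<0$. Where $\chi_2R=0$ we get $\partial_tE=U'<0$.

*Case 3: both parents differ.* Now $c_0=0$. If $|x|\ge0.1$ or $t\ge4$, then $\mathcal B\ge c_*^2$. So let $|x|\le0.1$ and $1\le t\le4$. With $a=\bar\eta+\chi_4$ we have
$$E=A_-^2+A_+^2+2a(A_-\alpha_-+A_+\alpha_+)+a^2+U.$$
This function is even in $x$, nondecreasing in $|x|$, and independent of $x$ for $|x|\le0.05$. By symmetry it suffices to consider
$$h=\sqrt E-\mu\chi_3(t)\,x.$$

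Let $t\le3$, so that $\partial_tE=U'<0$. If $x\ge0$ or $t\le2$, then $\partial_th<0$. If $x<0$ and $t>2$, then $\partial_xh\le-\mu\chi_3<0$.

Let $3\le t\le4$. If $x\le0.05$, then $\partial_xh\le-\mu$. On the rectangle $[0.05,0.1]\times[3,4]$ we compare $h$ with
$$h_0=\big(A_+^2+2\chi_4A_+\alpha_++\chi_4^2\big)^{1/2}-\mu x.$$
On the zero set of $h_0$ the square root is at least $\mu/20$, so $h_0$ is smooth near this set.

The function $h_0$ has no zero at $t=4$. At a zero with $3<t<4$ we have $\partial_th_0>0$. At a zero with $t=3$ we have $\partial_xh_0\ne0$, by the choice of $\mu$. Hence there is $\delta_1\in(0,\mu/40)$ such that $|dh_0|\ge\delta_1$ on the compact set $\{|h_0|\le\delta_1\}$.

As $\varepsilon_0\to0$, $h$ tends uniformly to $h_0$, and $dh$ tends uniformly to $dh_0$ on this set. So for small $\varepsilon_0$, the inequality $|h|\le\delta_1/2$ implies $|dh|\ge\delta_1/2$. This proves regularity.

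It remains to prove the lower bound. It is clear where $z=0$ or $\mathcal B\ge c_*^2$. In Case 3 with $3\le t\le4$ it has just been proved.

The remaining region is Case 3 with $|x|\le0.1$ and $2\le t\le3$. There $(h,dh)$ depends continuously on $(x,t,\bar\eta,U,U')$. These parameters range over a compact set if we allow $\bar\eta,U\ge0$ and $U'\le0$, and require $E\ge c^2$. On this set, $h=0$ forces $x>0$ and $t>2$. Then $\partial_th<0$ if $t<3$. If $t=3$, the previous estimates apply, and they remain valid for the limiting parameters. So $(h,dh)$ never vanishes, and compactness gives the bound. $\blacksquare$

We now fix the constants. For use in §4, choose diffeomorphisms $\theta_1,\theta_2$ of $\mathbb R$, with $0<\theta_j'\le1$ and $\theta_1$ odd, such that
$$\begin{aligned}
\theta_1(x+2)&=\theta_1(x)+1,&\qquad\theta_1(x)&=x\quad(|x|\le0.3),\\
\theta_2(t+16)&=\theta_2(t)+8,&\qquad\theta_2(t)&=t-8\quad(8\le t\le14).
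\end{aligned}\tag{3.4}$$
Put
$$V=\partial_t+v_0\partial_x,\qquad v_0=\frac{\max\ell'}{\min\theta_1'}.$$
Choose $\nu\ge1$ with $\nu\min\theta_2'>v_0C_0$. Then choose $\varepsilon$ with $4(1+2\nu)\varepsilon^2\le\varepsilon_0/2$. Finally put
$$\eta(N)=\min\{\varepsilon_0,\ \varepsilon_N^2/C_1\}.$$

**Proposition 3.4.** *There is $\delta>0$, independent of $N$, with the following property. Suppose that $\xi$ and $\xi'$ agree on at most $N$ consecutive sites of any row. Let $0<\eta,\eta'\le\eta(N)$, and let $e\in[0,\varepsilon_0/2]$ be a constant. Then $(z,E+e)$ is $\delta$-regular everywhere.*

*Moreover, let $\hat F=z+\langle\hat w,s\rangle$, where $|\hat w|^2=E+e$ and $\hat w$ obeys a fixed $C^1$-bound. For every $c>0$, the quantity $|\hat F|+|d\hat F|$ has a positive lower bound on $\{E+e\ge c^2\}$, independent of the patterns and of $N$.*

*Proof.* Work in a cell. For $|x|\le0.2$ and $t\le5$ we have $u=u^-$. By Lemma 3.1(b), Lemma 3.3 applies with $U=|u|^2+e$.

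Outside this zone $z=0$. After a reflection we may assume $0\le x\le1$. If $c_+\ne0$, then $E\ge\kappa_0^2$ by Lemma 3.2. So let $c_+=0$. Then Lemma 3.1(a) applies, and there are three cases.

- If $t\le5$ and $x\ge0.2$, then $E=\chi_1^2d^2+|u^-|^2$. Hence $\partial_tE\le C_1\eta(N)-2\varepsilon_N^2<0$.
- If $t\ge5$ and $c_-=0$, then $E=(1-\chi_8)^2d^2+|u^-|^2$. Hence $\partial_tE<0$.
- If $t\ge5$ and $c_-\ne0$, then $c_0\ne0$. By Lemma 3.2, $E\ge c_*^2$ for $x\le0.15$, and also for $x\le0.3$ when $t\ge6$. At all other points
$$E=(1-\chi_8)^2d^2+R(x/\ell)^2+|u^-|^2.$$
Here $V(R(x/\ell))\le0$ and $V|u^-|^2\le2(v_0C_0-\nu)|u^-|^2<0$. Hence $VE<0$.

This proves regularity.

For the last assertion, suppose that $|\hat w|\ge c$ and that $|\hat F|+|d\hat F|$ is small. The derivative along the sphere forces $s$ to be close to $\pm\hat w/|\hat w|$. Then $|h|+|dh|$ is small for $h=z\pm|\hat w|$. This is impossible where $z=0$, and Lemma 3.3 excludes it elsewhere. $\blacksquare$

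We record what these proofs show in a cell with $c_-\ne0$ and $c_+=0$.

**(3.5)** At each point with $-0.1\le x\le1$, either $E\ge\kappa_0^2$ and $x\le0.3$, or $E$ has negative derivative along one of $\partial_t$, $V$, $\partial_x$. The field $\partial_x$ is used only when $x\le0.2$.

## §4 The proof of the main result

We first choose the patterns. The *dilation* $D\xi$ of a pattern $\xi$ is defined, for $(p,k)\in\mathcal S$, by
$$D\xi(2p,2k)=D\xi(2p\pm1,2k+1)=\xi(p,k),\qquad D\xi(2p+2,2k)=1.\tag{4.1}$$
One checks directly that $D\xi$ satisfies (3.1). Dilation takes the translate of $\xi$ by $v$ to the translate of $D\xi$ by $2v$.

Let $\xi_0(p,k)=1$ if $3$ divides $p$, and $\xi_0(p,k)=-1$ otherwise. This is a $G$-invariant pattern. Put $\xi_i=D^i\xi_0$.

**Lemma 4.1.** *The stabilizer of $\xi_i$ in $G$ is $2^iG$. If $i\le j$, then a translate of $\xi_i$ and a different translate of $\xi_j$ agree on at most $N_i=12\cdot2^i$ consecutive sites of any row.*

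*Proof.* Two doubly periodic patterns which agree on a whole row agree on all later rows, and hence are equal. In particular, every row of $\xi_i$ contains a $-1$.

Suppose that $v=(v_1,v_2)\in G$ stabilizes $D\xi_i$. Odd rows of $D\xi_i$ contain two adjacent entries $-1$, while even rows do not. So $v_2$ is even. In row $2k$, the entries $-1$ occur only at positions congruent to $2k$ modulo $4$. So $v_1\equiv v_2\bmod4$. Hence $v=2v'$, where $v'\in G$ stabilizes $\xi_i$. The first assertion follows by induction.

The rows of $\xi_i$ have period $3\cdot2^i$ sites. If $j\le i+1$, the second assertion therefore follows from the first sentence of the proof.

Let $j\ge i+2$ and put $r=2^{i+2}$. In every $r$-th row of $\xi_j$, the entries $-1$ are confined to every $r$-th site. By (3.1), agreement on $3r$ consecutive sites of some row gives agreement on $2r$ consecutive sites of one of these special rows. Then $\xi_i$ would have $r-1\ge3\cdot2^i$ consecutive entries $+1$ in a row. This is impossible. $\blacksquare$

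Put $\eta_i=\eta(N_i)$ and $f_i=f_{\xi_i}^{\eta_i}$. The patterns $\xi_i$ lie in different $G$-orbits, since their stabilizers differ. By Proposition 3.4 and Lemma 2.1, the Lagrangians $L_G(f_i,0)$ are embedded and pairwise disjoint, as soon as $K$ is small. They all lie in one tube.

It remains to connect them inside a fixed bounded region. In (2.3), take $\kappa>0$ with $8\kappa^2\le\varepsilon_0/2$.

**Proposition 4.2.** *There are $\delta>0$ and a $C^1$-bound, both independent of $i$, for which the following paths of $2^{i+1}G$-periodic maps exist.*

*(a) A path from $(f_{i+1},0)$ to $(f_{i+1},0)+\mathbf g$, along which each map is $\delta$-separated from its translates by $G\setminus2^{i+1}G$.*

*(b) A path from $(f_{i+1},0)$ to $(f_i\circ\Theta_0,0)$, along which each map is $\delta$-separated from its translates by $2G\setminus2^{i+1}G$.*

*Proof.* (a) First turn on the component $\kappa\langle\iota,s''\rangle$ of $\mathbf g$. This adds a constant $e\le8\kappa^2$ to $E$, so Proposition 3.4 applies. Then turn on the component $\iota$.

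For translates by $v\in2G$ we have $\Delta\equiv0$ throughout. For $v\notin2G$ we have $E+e\ge4\kappa^2$ everywhere during the second stage. The lower bound in Proposition 3.4 then gives (2.2).

(b) Write $\xi=\xi_i$ and $\eta=\eta_{i+1}$. The relevant translates of $D\xi$ are the patterns $D\xi'$, where $\xi'\ne\xi$ is a $G$-translate of $\xi$. All deformations below commute with these translations. The same $\eta$ is used for both patterns, so $d=0$.

Let $\Theta=(\theta_1,\theta_2)$ be as in (3.4). Let $E_0$ be the function $E$ of the pair $D\xi,D\xi'$. Let $E_1$ be the function $E$ of the pair $\xi,\xi'$, composed with $\Theta$.

*Step 1: removing the superfluous tilts.* The tilts in $f^\eta_{D\xi}$ are of three kinds.

The tilts of the sites $(2p+1,2k+1)$, for $(p,k)\in\mathcal S$, add up to the tilt of $f^\eta_\xi\circ\Theta$. We keep them.

The tilts of the even rows contribute to a difference only in cells where exactly one parent differs. On their supports $\mathcal B\ge c_*^2$. So we can scale them to zero without losing regularity.

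The remaining tilt of a site $(2p-1,2k+1)$ is supported in $|x-2p|\le0.15$, $10\le t-16k\le13$. Choose a function $\rho$ supported in $[-0.5,0.5]\times[9,14]$ and equal to $1$ near $[-0.15,0.15]\times[10,13]$. Put
$$C=\sum_{(p,k)\in\mathcal S}\xi(p,k)\,\rho(x-2p,\,t-16k).$$
The summands have disjoint supports. We turn on $C$ as the second component of $\mathbf f$, then scale the remaining tilts to zero, and then turn $C$ off again.

On the support of a summand for which $\xi(p,k)=\xi'(p,k)$, the difference is unaffected. Suppose that $\xi(p,k)\ne\xi'(p,k)$. Then $E_0\ge\kappa_0^2$ on this support, by Lemma 3.2 for the site $(2p,2k)$. We check (2.2) in the three stages.

- In the first stage, Proposition 3.4 bounds $|F|+|dF|$ from below.
- In the second stage, $F$ changes only where $|\Delta|=2$.
- In the third stage, $z=0$ and $E_0\ge\kappa_0^2$, so $|F|+|dF|$ is again bounded below.

*Step 2: interpolation.* Let $\langle w_0,s'\rangle$ and $\langle w_1,s'\rangle$ be the parts of $f^\eta_{D\xi}$ and $f^\eta_\xi\circ\Theta$ that are linear in $s$. Keep the tilt fixed, and replace the linear part by
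$$\cos\tau\,\langle w_0,s'\rangle+\sin\tau\,\langle w_1,s''\rangle,\qquad0\le\tau\le\pi/2.$$
For a difference, $E$ becomes
$$E_\tau^*=\cos^2\tau\,E_0+\sin^2\tau\,E_1.$$
We check regularity on the preimage under $\Theta$ of a cell of the pair $\xi,\xi'$, with data $c_\pm,c_0$.

Translate coordinates so that this preimage is $[-2,2]\times[0,16]$, and so that $\Theta$ is the identity on $[-0.3,0.3]\times[0,6]$. Number the rows so that row $0$ starts at $t=0$. By (4.1), the values of $\frac12(D\xi-D\xi')$ are as follows.

| Row | Values |
|---|---|
| $-1$ | $c_\pm$ at $\pm2$, and $0$ at $0$ |
| $0$ | $c_\pm$ at $\pm1$ and at $\pm3$ |
| $1$ | $c_0$ at $0$, and $0$ at $\pm2$ |
| $2$ | $c_0$ at $\pm1$ |

On the zone $|x|\le0.2$, $0\le t\le5$, the functions $E_0$ and $E_1$ have the same bump part. Their trace parts satisfy the hypotheses of Lemma 3.3, and these hypotheses are convex. So $(z,E^*_\tau)$ is regular on this zone.

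Outside the zone $z=0$, and after a reflection we may assume $0\le x\le2$.

Suppose that $c_+\ne0$. Lemma 3.2 gives $E_1\ge\kappa_0^2$. Applied to the sites $(1,0)$ and $(2,-1)$, it also gives $E_0\ge\kappa_0^2$.

Suppose that $c_+=c_-=0$. Then $E_0$ and $E_1$ consist only of decaying traces. Both are positive and have negative $t$-derivative.

Finally suppose that $c_+=0$ and $c_-\ne0$. We distinguish three ranges of $t$.

(i) Let $t\le5$, so that $x\ge0.2$. Again only decaying traces occur, and $\partial_tE_0,\partial_tE_1<0$.

(ii) Let $5\le t\le6$. For $x\le0.15$ both functions are at least $c_*^2$. For $x\ge0.15$ we have
$$E_0=R(x/\ell)^2+U_0,\qquad E_1=R(\theta_1(x)/\ell)^2+U_1,$$
where $U_0,U_1$ are the trace parts. Lemma 3.1(a) and the choice of $v_0$ and $\nu$ give $VE_0<0$ and $VE_1<0$.

(iii) Let $6\le t\le16$. By Lemma 3.2, $E_1\ge c_*^2$ for $x\le1.7$, and $E_0\ge\kappa_0^2$ for $x\le0.9$. So we may assume $x\ge0.9$. There $E_1=A(\theta_1(x))^2+U_1$, and hence
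$$\partial_tE_1<0,\qquad VE_1<0.\tag{4.2}$$
For $x\le1.7$ we have $\theta_1(x)\in[0.3,0.7]$, where all translates of $\beta$ by integers are constant. Thus
$$\partial_xE_1\le0\qquad(0.9\le x\le1.7).\tag{4.3}$$

If $t\le8$, then $E_0=A(x)^2+U_0$, so $\partial_tE_0<0$ and we are done.

If $t\ge8$, apply (3.5) to the cell of $D\xi,D\xi'$ centred at $x=1$. One possibility is that $E_0\ge\kappa_0^2$ and $x\le1.3$. Then $E^*_\tau\ge\kappa_0^2$. The other possibility is that $E_0$ has negative derivative along $\partial_t$, along $V$, or along $\partial_x$ with $x\le1.2$. By (4.2) and (4.3), $E^*_\tau$ then has negative derivative along the same field for $\tau<\pi/2$. For $\tau=\pi/2$ we use (4.2).

This proves regularity along the interpolation, with a constant independent of $i$.

*Step 3: the remaining deformations.* Rotate $s''$ back to $s'$, which does not change $E$. We arrive at $f^\eta_\xi\circ\Theta$.

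Next deform $\Theta$ linearly to $(x/2,t/2)$. This is a path of diffeomorphisms which carry translation by $2v$ to translation by $v$, so it preserves the critical values of all the differences.

Finally increase $\eta$ from $\eta_{i+1}$ to $\eta_i$, using Proposition 3.4.

All the $C^1$-bounds and separation constants above are independent of $i$. $\blacksquare$

We can now prove a more general form of the main result.

**Theorem 4.3.** *Let $K\subset\mathbb C^l$ be a closed Lagrangian submanifold, where $l\ge5$. Let $m\ge11$ and $n=l+m+2$. There are an open ball $B\subset\mathbb C^n$ and a Lagrangian $L\subset B$, diffeomorphic to $K\times T^2\times S^m$, whose Liouville and Maslov classes are pulled back from $K$, and which has infinitely many pairwise disjoint images under Hamiltonian diffeomorphisms compactly supported in $B$.*

*Proof.* Let $\delta\le1$ work in Propositions 3.4 and 4.2. After rescaling, we may assume that $K$ lies in the ball of radius $\delta/3$. The rescaling is undone in $\mathbb C^n$ at the end.

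Choose a tube $\mathcal U'$ as in Lemma 2.3 which contains all the Lagrangians $L_{2G}(f_{i+1},0)$. Choose $\mathcal U$ large enough for Lemma 2.3. We also require its interior to contain all the $L_G(f_i,0)$, the isotopies given by Proposition 4.2(a), and the $\Theta_0$-images of those given by Proposition 4.2(b). This is possible by the uniform $C^1$-bounds.

Let $B$ contain $\Phi(\mathcal U)$ and the support of a Hamiltonian isotopy generating $\psi$. None of these choices depends on $i$. The Lagrangians
$$L_i=\Phi\big(L_G(f_i,0)\big)\subset B$$
are embedded and pairwise disjoint.

Write $\sim$ for Hamiltonian isotopy with compact support in $B$. Using in turn Proposition 4.2(a), Lemma 2.3 and Proposition 4.2(b), we obtain
$$L_{i+1}\ \sim\ \Phi\,\Xi\big(L_{2G}(f_{i+1},0)\big)\ \sim\ \Phi\,\Theta_0\big(L_{2G}(f_{i+1},0)\big)\ \sim\ L_i.$$
Since $f_0$ is $G$-periodic, scaling it to zero gives $L_0\sim\Phi(Q\times K)$. So we may take $L=\Phi(Q\times K)$. $\blacksquare$

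*Proof of the Theorem.* Apply Theorem 4.3 with $m=n-7$ and with $K\subset\mathbb C^5$ a product of five circles of area $1$. Then $L$ is monotone and its group of periods is $\mathbb Z$. Rescale $\mathbb C^n$ by $\sqrt\sigma$. For small $\sigma$, the rescaled ball embeds in $M$ by Darboux's theorem. $\blacksquare$

*Proof of Corollary 2.* Let $L_j$, for $j\in\mathbb Z/N$, be disjoint Hamiltonian images of $L_0$ in the ball $B\subset\mathbb C^{18}$ constructed above. Let $H^j_t$ generate an isotopy taking $L_0$ to $L_j$, and let $\bar H^j_t$ generate its inverse. Choose functions $\rho_j$ with disjoint compact supports in $B$ such that $\rho_j=1$ near $L_j$.

On $B\times B$, with points $(a,a')$, the Hamiltonian
$$\sum_j\rho_j(a)\,H_t^{j+1}(a')$$
takes $L_j\times L_0$ to $L_j\times L_{j+1}$, for all $j$ at once. Next, the Hamiltonian
$$\sum_j\rho_{j+1}(a')\,\bar H^j_t(a)$$
takes $L_j\times L_{j+1}$ to $L_0\times L_{j+1}$. The exchange of the two factors is unitary. It is therefore realized on $B\times B$ by a Hamiltonian diffeomorphism supported in a fixed larger ball.

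The composition of these three maps permutes the disjoint Lagrangians $L_j\times L_0$ cyclically. This proves the claim for $L_0\times L_0\subset\mathbb C^{36}$. For $n>36$, multiply by circles of area $1$ and cut off the Hamiltonians. Finally rescale and apply Darboux's theorem. $\blacksquare$

**Remark 4.4.** The dimension bounds have not been optimized. The sphere factor is used to reduce the critical values of $F$ to those of $z\pm\sqrt E$, so the proof does not cover tori. In Corollary 2 the diffeomorphism depends on $N$. Thus we exclude finite packing numbers and uniform recurrence for Bohr–Sommerfeld Lagrangians in general, but we do not decide the recurrence conjecture for a single diffeomorphism in this class.
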